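# Invertible perverse sheaves on commutative algebraic groups

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected commutative algebraic group over a finite field $k$ of order $q$ and characteristic $p$. Denote by $k_n\subset\bar k$ the extension of degree $n$. Sheaves have coefficients in $\bar{\mathbb Q}_\ell$, $\ell\ne p$, and we identify $\bar{\mathbb Q}_\ell$ with $\mathbb C$. A character $\chi$ of $G(k_n)$ is the trace function of a local system $L_\chi$. If $M$ is a perverse sheaf on $G$ with trace function $t_M$, then
$$\hat t_M(\chi):=\sum_{x\in G(k_n)}t_M(x)\chi(x)$$
is the trace of the geometric Frobenius $\mathrm{Fr}_n$ of $k_n$ on $R\Gamma_c(G_{\bar k},M\otimes L_\chi)$.

We say that a property holds for *almost all* $\chi$ if the proportion of characters of $G(k_n)$ that violate it is $O(q^{-n})$. Forey, Fresán, and Kowalski [FFK] proved that, for almost all $\chi$, the above complex lies in degree $0$ and has one and the same dimension. We call this number the *rank* of $M$ and denote it by $\operatorname{rk}M$; in loc. cit. it is the tannakian dimension. Perverse sheaves modulo those of rank $0$ form a tannakian category under convolution.

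Let $\mathbb L(G)$ be the group of invertible objects of the geometric version of this category. Its elements are the simple perverse sheaves of rank $1$ on $G_{\bar k}$ that come from a finite field. The general theory leaves the structure of $\mathbb L(G)$ open. It is known when $G$ is a unipotent group, a torus, or an abelian variety. We determine it for every $G$.

**0.2.** *Remarks.* (i) $\mathbb L(G)$ is the character group of the tannakian fundamental group. The determinant of any perverse sheaf lies in it.

(ii) If $M$ has rank $1$ and is pure of weight $0$, then $|\hat t_M(\chi)|=1$ for almost all $\chi$. So the problem is to find all analogues of Gauss sums on $G$.

**0.3.** Let $H=U\times T$ be the maximal connected affine subgroup of $G$, with $U$ unipotent and $T$ a torus. Put $A:=G/H$ and $S:=G/U$. Let $Y$ be the Serre dual of $U$ (see 1.5), so that the restriction of $\chi$ to $U(k_n)$ is a point $y=y(\chi)\in Y(k_n)$. Denote by $K_0$ and $K$ the perfect closures of $k(Y)$ and $\bar k(Y)$, and by $\Xi$ the group of continuous characters of finite order of the absolute Galois group of $K$.

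Fix a non-trivial character $\psi$ of $\mathbb F_p$. A *Kummer sheaf* is a tame character of finite order of $\pi_1(\mathbb G_{m,\bar k})$, viewed as a local system. Let $\Sigma$ be the set of pairs $(\lambda,\kappa)$, where $\lambda$ is a primitive cocharacter of $T_{\bar k}$ and $\kappa$ is a Kummer sheaf. Choosing one cocharacter from each pair $\lambda^{\pm1}$ gives a subset $\Sigma^+\subset\Sigma$.

There are three sources of invertible objects:

(a) The skyscrapers $\delta_g$, $g\in G(\bar k)$. Their Fourier coefficients are $\chi(g)$.

(b) The sheaves $P(\rho,f)$, $\rho\in\Xi$, $f\in T(K)$, defined in 3.2. Their Fourier coefficients are $\rho(\mathrm{Fr}_y)\chi(f(y))$.

(c) The sheaves $\mathcal G(\lambda,\kappa):=\lambda_*(L_\psi\otimes\kappa)[1]$, $(\lambda,\kappa)\in\Sigma$. Their Fourier coefficients are Gauss sums.

A point $u\in U(\bar k)$ defines, by duality, a character $\rho_u\in\Xi$.

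**Theorem.** *The map*
$$G(\bar k)\times\Xi\times T(K)\times\mathbb Z^{(\Sigma^+)}\to\mathbb L(G),\qquad (g,\rho,f,m)\mapsto\delta_g\,P(\rho,f)\prod_{\sigma\in\Sigma^+}\mathcal G(\sigma)^{m(\sigma)},\tag{0.3.1}$$
*is a surjective homomorphism. Its kernel consists of the elements $(h^{-1},\rho_u,t,0)$ with $h=(u,t)\in H(\bar k)$. Thus there is an exact sequence*
$$1\to\Xi\to\mathbb L(G)\to S(K)\times\mathbb Z^{(\Sigma^+)}\to1.\tag{0.3.2}$$

The answer is not the product of the answers for $U$, $T$, and $A$. For instance, the quotient of $\mathbb L(\mathbb G_a\times\mathbb G_m)$ by $\mathbb L(\mathbb G_a)\times\mathbb L(\mathbb G_m)$ is $K^\times/\bar k^\times$, a free $\mathbb Z[1/p]$-module of infinite rank.

**0.4.** For unipotent $G$ the theorem follows from the Fourier transform of Deligne, Katz–Laumon [KL], and Saibi [Sa]. For $\mathbb G_m$ it is due to Katz [K], and for tori to Gabber and Loeser [GL]. For abelian varieties it is due to Weissauer [W]; see also [KW]. To my knowledge, the groups of mixed type, such as generalized Jacobians, have not been treated. Fiber functors and objects of rank $0$ for arbitrary $G$ are studied in [Z].

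Our proof has two parts. First we show that an invertible object is supported on a single coset of $H$. Otherwise we could integrate out the affine directions while keeping a strict bound on the dimension of supports in every fiber over $A$. The resulting sheaf on $A$ would contradict the formula of Umezaki, Yang, and Zhao [UYZ] for the determinant of cohomology. Then, on $H$, we apply the Fourier transform along $U$ and use the theorem of Gabber and Loeser over the algebraic closure of $K$.

**0.5.** The classification yields a formula for determinants of cohomology in any dimension, with no condition on ramification. Let $X$ be a separated $k$-scheme of finite type, $h:X\to G$ a morphism, and $F$ a bounded constructible complex on $X$. For a character $\chi$ of $G(k_n)$ set
$$\Delta(\chi):=\prod_i\det\bigl(\mathrm{Fr}_n;\,H^i_c(X_{\bar k},F\otimes h^*L_\chi)\bigr)^{(-1)^i}.$$
Given a finite étale $k$-algebra $E$, a $k$-homomorphism $\lambda:\operatorname{Res}_{E/k}\mathbb G_m\to T$, and a character $\kappa$ of $E^\times$, we have the Gauss sum
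$$\tau(\chi):=(-1)^{[E:k]}\sum_{x\in(E\otimes k_n)^\times}\psi(\operatorname{Tr}x)\,\kappa(\operatorname{Nm}x)\,\chi(\lambda(x)).\tag{0.5.1}$$
The trace is taken to $\mathbb F_p$ and the norm to $E$. For $E=0$ the sum is $1$.

**Theorem.** *There exist $\alpha\in\bar{\mathbb Q}_\ell^\times$, $g\in G(k)$, $f\in T(K_0)$, a character $\rho$ of finite order of the absolute Galois group of $K_0$, and a triple $(E,\lambda,\kappa)$, such that for almost all $\chi$*
$$\Delta(\chi)=\alpha^n\,\rho(\mathrm{Fr}_y)\,\chi\bigl(g\,f(y)\bigr)\,\tau(\chi),\qquad y=y(\chi).\tag{0.5.2}$$

**Corollary.** *There is $\beta\ne0$ such that, after discarding a proportion $O(q^{-n})$ of the characters, the numbers $\beta^{-n}\Delta(\chi)$ either are roots of unity of bounded order, or become equidistributed on the unit circle as $n\to\infty$. The first case occurs if and only if (0.5.2) holds with $E=0$ and $f$ constant.*

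For curves, the dependence of $\Delta$ on $\chi$ is governed by Laumon's product formula [L2] and the local results of Deligne and Henniart [DH]. In higher dimension, see [S] for tame sheaves, [GL] for Kummer twists, and [UYZ] for unramified twists. In (0.5.2) both $F$ and $h^*L_\chi$ may be wildly ramified. The shape of the right-hand side is familiar from difference and differential equations of rank one in characteristic $0$; see [LS], [CFFL].

**0.6.** In §1 we collect the properties of the rank. The support theorem is proved in §2 and the classification in §3. In §4 we descend to $k$ and prove the statements of 0.5.

*Questions.* (i) Our construction of $\rho$ and $f$ passes through the Fourier transform. Can they be read directly from the ramification of $F$ at infinity?

(ii) What replaces (0.5.2) at the exceptional characters?

## 1. The rank

**1.1.** We write $D(X)$ for the bounded constructible derived category; direct images are derived. On a group, $*$ is convolution with compact supports. The Euler characteristic with compact supports is denoted by $\operatorname{eu}$. A *constituent* of a complex is a Jordan–Hölder factor of one of its perverse cohomology sheaves, counted with multiplicity.

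Complexes over $\bar k$ are assumed to have a *model* over some $k_n$. We call such a complex *pure* if it has a pure model. A pure perverse sheaf is a direct sum of simple ones ([BBD] 5.3.8), and every simple perverse sheaf is pure ([Laf], [D3]).

We use the following from [FFK], Theorem 1 and Chapter 3.

**Theorem.** *Let $M$ be a perverse sheaf on $G$. For almost all $\chi$ the map $R\Gamma_c(G_{\bar k},M\otimes L_\chi)\to R\Gamma(G_{\bar k},M\otimes L_\chi)$ is an isomorphism, both complexes lie in degree $0$, and their dimension is a constant $\operatorname{rk}M$. The quotient of the category of perverse sheaves by those of rank $0$ is tannakian under $*$, with dimension function $\operatorname{rk}$.*

The dual of $M$ is $M^\vee:=\mathrm{inv}^*DM$, where $D$ is Verdier duality.

**1.2.** Let $M$ be a model over $k$ of an element of $\mathbb L(G)$. Then $\hat t_M(\chi)$ is, for almost all $\chi$, the eigenvalue of $\mathrm{Fr}_n$ on the line $H^0_c(G_{\bar k},M\otimes L_\chi)$. By Schur's lemma, changing the model multiplies it by $\alpha^n$ for some $\alpha$.

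**Lemma.** *Suppose $C\in D(G)$ is such that $R\Gamma_c(G_{\bar k},C\otimes L_\chi)$ is a line in degree $0$ for almost all $\chi$. Then exactly one constituent $M$ of $C$ has non-zero rank. It is a model of an element of $\mathbb L(G)$, and $\hat t_M(\chi)=\hat t_C(\chi)$ for almost all $\chi$.*

*Proof.* Apply 1.1 to all the constituents of $C$. For almost all $\chi$ the perverse spectral sequence degenerates, so the ranks of the constituents add up to $1$. This gives $M$ and the equality of traces. Since $M$ is simple over $k$, the sheaf $M_{\bar k}$ is a direct sum of Galois conjugates of a simple sheaf ([BBD] 5.3.9). The summands have equal ranks, so there is only one. $\square$

The lemma applies to $M*N$, where $M,N$ are models of elements of $\mathbb L(G)$. We get a model $MN$ of their product with $\hat t_{MN}=\hat t_M\hat t_N$ for almost all $\chi$. By Verdier duality and 1.1, $\hat t_{M^\vee}=\hat t_M^{-1}$ for almost all $\chi$.

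Now let $M$ be any perverse sheaf of rank $r$, and let $C$ be the summand of $M^{*r}$ on which the symmetric group acts by the sign character. By the Künneth formula,
$$R\Gamma_c(G_{\bar k},C\otimes L_\chi)=\Lambda^rH^0_c(G_{\bar k},M\otimes L_\chi)$$
for almost all $\chi$. So the lemma provides a model $\det M$ of an element of $\mathbb L(G)$ such that, for almost all $\chi$,
$$\hat t_{\det M}(\chi)=\det\bigl(\mathrm{Fr}_n;\,H^0_c(G_{\bar k},M\otimes L_\chi)\bigr).\tag{1.2.1}$$

**1.3. Lemma.** *Let $\pi:G_1\to G_2$ be a homomorphism of connected commutative groups with finite kernel. Then $\pi_*$ preserves perversity, purity, convolution, and rank.*

*Proof.* The morphism $\pi$ is finite, so only the rank needs an argument. The map $\chi\mapsto\chi\circ\pi$ is a homomorphism between the character groups of $G_2(k_n)$ and $G_1(k_n)$. Its image has index $|\ker\pi(k_n)|$, which is bounded. Hence $\chi\circ\pi$ satisfies the conclusion of 1.1 for $M$ for almost all $\chi$. Now use the projection formula. $\square$

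**1.4.** The next lemma is a simple case of the generic Fourier inversion of [FFK].

**Lemma.** *Let $M$ be a geometrically simple perverse sheaf on $G$, pure of weight $0$, and let $c\in G(k)$. Let $\mathcal X_n$ be sets that contain almost all characters of $G(k_n)$. If $M_{\bar k}\not\simeq\delta_c$, then*
$$\frac1{|G(k_n)|}\sum_{\chi\in\mathcal X_n}\hat t_M(\chi)\chi(c)^{-1}=O(q^{-n/2}).$$

*Proof.* The same average over all characters equals $t_M(c)$. This is $O(q^{-n/2})$, since the stalk $M_c$ lies in negative degrees and $\mathcal H^{-i}M$ has weights $\le-i$.

Since $\mathcal H^{-i}M$ is supported in dimension $\le i$, we have $\sum_x|t_M(x)|^2=O(1)$. By Parseval's identity, the mean of $|\hat t_M|^2$ is bounded. By Cauchy–Schwarz, the characters outside $\mathcal X_n$ contribute $O(q^{-n/2})$. $\square$

**1.5.** *A digression on the Fourier transform* (see [Sa], and [KL] for vector groups).

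Put $d:=\dim U$. The Serre dual of $U$ is a perfect unipotent group of dimension $d$. Perfection does not affect étale sheaves, so we fix a smooth model $Y$ of it. As a variety, $Y$ is an affine space. There is an invertible local system $\mathcal E$ of finite order on $U\times Y$, multiplicative in each variable. The trace functions of its restrictions $\mathcal E_y$ identify $Y(k_n)$ with the character group of $U(k_n)$. Its restriction to $u\times Y$ is the character $\rho_u$ of 0.3.

For any variety $B$ we have the functor
$$\mathcal F:D(U\times B)\to D(Y\times B),\qquad \mathcal FM:=\mathrm{pr}_{Y\times B\,!}(\mathrm{pr}_{U\times B}^*M\otimes\mathcal E)[d].$$
It is an equivalence, is exact for the perverse t-structures, preserves purity, and commutes with base change in $B$. For a geometric point $y$ of $Y$ set
$$M_y:=(\mathcal FM)|_{y\times B}[-d]=\mathrm{pr}_{B!}(M\otimes\mathcal E_y).$$
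If $B$ is a commutative group, then the Künneth formula gives
$$\mathcal F(M*N)\simeq(\mathcal FM*_Y\mathcal FN)[-d],\qquad (M*N)_y\simeq M_y*N_y,\tag{1.5.1}$$
where $*_Y$ is convolution along the fibers over $Y$.

Suppose $B$ is the product of a torus and an abelian variety. The sheaves $L_\chi$ on $B$ are tame at infinity, so twisting by them does not change Euler characteristics, by Deligne's theorem [I]. Hence $\operatorname{rk}=\operatorname{eu}$ on $B$. For a perverse $M$ on $U\times B$ the function $y\mapsto\operatorname{eu}(M_y)$ is constructible, and therefore
$$\operatorname{rk}M=\operatorname{eu}(M_y)\tag{1.5.2}$$
for every geometric point $y$ of some dense open subset of $Y$.

## 2. The abelian quotient

In this section and the next one we work over $\bar k$, and enlarge $k$ whenever a model is needed.

**2.1.** Write $G_a$ for the fiber of $G\to A$ over $a\in A(\bar k)$. Call a perverse sheaf $M$ on $G$ *diffuse* if $M|_{G_a}\in{}^pD^{\le-1}$ for every $a$, that is,
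$$\dim\{x\in G_a:(\mathcal H^jM)_x\ne0\}\le-j-1\quad\text{for all }a,j.\tag{2.1.1}$$
A direct summand of a diffuse sheaf is diffuse. Since ${}^p\mathcal H^0(M|_{G_a})$ is a quotient of $M$, a simple $M$ is diffuse unless it is supported on one fiber.

**Proposition.** *A pure diffuse perverse sheaf cannot have rank $1$. Therefore every element of $\mathbb L(G)$ is supported on a coset of $H$.*

We prove this for $A$ in 2.2, for $T\times A$ in 2.4, for $U\times T\times A$ in 2.5, and in general in 2.6. In each case $M$ denotes a supposed counterexample. Passing to a summand, we can assume that $M$ is simple.

**2.2.** Let $G=A$. This case is contained in [W]; here is a short proof.

We use the twist formula of [UYZ]. For a complex $N$ on a smooth projective variety $V$ over a finite field and an invertible local system $L$, it says that
$$\det(\mathrm{Fr};R\Gamma(V_{\bar k},N\otimes L))=\det(\mathrm{Fr};R\Gamma(V_{\bar k},N))\cdot L(\mathrm{cc}\,N).\tag{2.2.1}$$
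Here $\mathrm{cc}\,N\in CH_0(V)$ is T. Saito's characteristic class, and $L$ is evaluated on a closed point by its Frobenius eigenvalue. The class $\mathrm{cc}\,N$ commutes with finite extensions of the base field.

Choose a model of $M$ of weight $0$. Let $c\in A(k)$ be the sum, in the group $A$, of the geometric points of the zero-cycle $\mathrm{cc}\,M$, counted with multiplicities. For every character $\chi$ of $A(k_n)$ we have $L_\chi(\mathrm{cc}\,M)=\chi(c)$. Since $\operatorname{rk}M=1$, the trace and the determinant of Frobenius agree for almost all $\chi$. So (2.2.1) over $k_n$ gives
$$\hat t_M(\chi)=\beta^n\chi(c),$$
where $\beta$ is a constant, and $|\beta|=1$ by purity. The average in 1.4 then has absolute value tending to $1$. Hence $M\simeq\delta_c$, which is not diffuse. $\square$

**2.3.** Following [GL], we remove a torus one factor at a time. We need control of every fiber over $A$, which part (ii) below provides.

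**Lemma.** *Let $B$ be a variety, $\pi:\mathbb G_m\times B\to B$ the projection, and $N\in D(\mathbb G_m\times B)$. For all but finitely many Kummer sheaves $\kappa$:*

*(i) the map $\pi_!(N\otimes\kappa)\to\pi_*(N\otimes\kappa)$ is an isomorphism;*

*(ii) $R^2\pi_!(\mathcal H^jN\otimes\kappa)=0$ for every $j$.*

*Proof.* (i) This is in [GL], §2; we recall the argument. Let $\jmath$ be the open embedding into $\mathbb P^1\times B$. Let $\Psi$ be the tame nearby cycles of $N$ along $0\times B$, and $\gamma$ a topological generator of the tame inertia group. Up to a shift, the restriction of $\jmath_*(N\otimes\kappa)$ to $0\times B$ is the cone of $\kappa(\gamma)\gamma-1$ on $\Psi$. As $\Psi$ is constructible, the endomorphism $\gamma$ is killed by a non-zero polynomial. The cone vanishes unless $\kappa(\gamma)^{-1}$ is one of its roots, and $\kappa(\gamma)$ determines $\kappa$. The same applies at $\infty$.

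(ii) Put $Q:=\mathcal H^jN$. The functor $R^2\pi_!$ commutes with base change. By noetherian induction, we may therefore replace $B$ by a non-empty open subset or by a finite cover. So we can assume that $B$ is smooth and connected, and that $Q$ is lisse on the complement $V\subset\mathbb P^1\times B$ of finitely many disjoint sections, which include $0$ and $\infty$. By [L1] 2.1.1, we can also assume that the Swan conductors of the fibers of $Q|_V$ are constant along these sections.

Twisting by $\kappa$ does not change the Swan conductors. By the same theorem, the extension by zero of $Q|_V\otimes\kappa$ to $\mathbb P^1\times B$ is locally acyclic over $B$ for *every* $\kappa$. Removing sections does not change $R^2\pi_!$, so $R^2\pi_!(Q\otimes\kappa)$ is lisse. Fix $b\in B(\bar k)$. The stalk at $b$ vanishes unless $\kappa^{-1}$ is a quotient of the local system $Q|_{V_b}$. This excludes finitely many $\kappa$. $\square$

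**2.4.** Let $G=T\times A$. We use induction on $\dim T$, starting from 2.2. Write $T=\mathbb G_m\times T'$ and $B=T'\times A$. Choose $\kappa$ as in 2.3 for $M$, and put $N:=\pi_!(M\otimes\kappa)$.

By 2.3(i), $N$ is perverse (Artin's theorem, as $\pi$ is affine) and pure (Deligne's theorem [D2]). By 1.5, $\operatorname{rk}N=\operatorname{eu}(N)=\operatorname{eu}(M)=1$.

Let us check that $N$ is diffuse. Fix $a$, and let $Z_j\subset T\times a$ be the set in (2.1.1). Over $T'\times a$:

- $R^0\pi_!(\mathcal H^jM\otimes\kappa)$ vanishes outside $\pi(Z_j)$, which has dimension $\le-j-1$.
- $R^1\pi_!(\mathcal H^jM\otimes\kappa)$ vanishes outside the set of points over which the fiber of $Z_j$ is infinite. This set has dimension $\le-j-2$.
- The higher direct images vanish by 2.3(ii).

The spectral sequence $R^i\pi_!(\mathcal H^jM\otimes\kappa)\Rightarrow\mathcal H^{i+j}N$ now gives (2.1.1) for $N$. This contradicts the induction hypothesis. $\square$

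**2.5.** Let $G=U\times T\times A$. Then $N:=\mathcal FM$ is a simple pure perverse sheaf on $Y\times T\times A$. Let $Z$ be its support, which is irreducible, and let $W$ be the closure of the image of $Z$ in $Y\times A$.

By (1.5.2), $W$ dominates $Y$. The map $W\to A$ is not constant: $\mathcal F$ is an equivalence over each point of $A$, and $M$ is not supported on one fiber. There are two cases.

(a) Suppose $\dim W=d$. Let $s$ be the separable degree of $W\to Y$. The constructible function $w\mapsto\operatorname{eu}(N|_{T\times w})$ has a constant value $e$ on a dense open subset of $W$. A general fiber of $W\to Y$ consists of $s$ points of this subset. So (1.5.2) gives $1=(-1)^dse$, and $s=1$.

Thus the function field of $W$ is purely inseparable over $\bar k(Y)$, and $W\to A$ defines a point of $A(K)$. But $K$ is a union of purely transcendental extensions of $\bar k$, and a rational map from an affine space to an abelian variety is constant. Hence
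$$A(K)=A(\bar k).\tag{2.5.1}$$
So $W\to A$ is constant, a contradiction.

(b) Suppose $\dim W>d$. Let $y\in Y(\bar k)$ be general. By generic base change ([D1], [KL] 1.1.7), the functor $N\mapsto N|_{y\times T\times A}[-d]$ commutes with Verdier duality on our $N$, up to a Tate twist. The support conditions and the upper bounds on weights for $N$ and $DN$ pass to a general fiber. Therefore $M_y$ is perverse and pure. It has rank $1$ by (1.5.2).

Let us check that $M_y$ is diffuse. Put $z:=\dim Z$. Choose a dense open $Z^\circ\subset Z$ on which $N$ is a local system in degree $-z$, and such that the fibers of $Z^\circ\to W$ have dimension at most $z-\dim W\le z-d-1$.

Since $N$ is simple, the set of points outside $Z^\circ$ where $\mathcal H^jN$ is non-zero has dimension $\le-j-1$. Its fiber over our general $y$ has dimension $\le-j-d-1$. Together, these two bounds show that for *every* $a$ the restriction of $\mathcal H^jN$ to $y\times T\times a$ is supported in dimension $\le-j-d-1$. As $\mathcal H^iM_y$ is the restriction of $\mathcal H^{i-d}N$, this is (2.1.1) for $M_y$. We get a contradiction with 2.4. $\square$

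**2.6.** Let $G$ be arbitrary. The groups $\operatorname{Ext}(A,\mathbb G_m)=A^\vee(\bar k)$ and $\operatorname{Ext}(A,\mathbb G_a)=H^1(A,\mathcal O_A)$ are torsion, hence so is $\operatorname{Ext}(A,H)$. Therefore multiplication by some positive integer on $A$ lifts to a homomorphism $A\to G$. Let $A'$ be its image.

The group $G/A'$ is affine, and $\pi:G\to(G/A')\times A$ is an isogeny compatible with the projections to $A$. By 1.3, $\pi_*M$ is pure of rank $1$. It is diffuse because finite direct images are t-exact and commute with base change. This contradicts 2.5, and the proposition in 2.1 is proved. $\square$

## 3. The affine subgroup

**3.1.** Let $\Omega$ be an algebraic closure of $K$. Perverse sheaves on $T_\Omega$ have non-negative Euler characteristic. Modulo those of Euler characteristic $0$, they form a tannakian category under convolution [GL]. Let $\mathbb H$ be its group of invertible objects. The elements of $\mathbb H$ are the simple perverse sheaves with $\operatorname{eu}=1$.

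Define $\widetilde\Sigma^+\supset\Sigma^+$ in the same way as $\Sigma^+$, but allowing $\kappa$ to be any continuous character of the tame fundamental group of $\mathbb G_m$. That group is the same over $\Omega$ and over $\bar k$. We need the following result of Gabber and Loeser ([GL] §8, in particular 8.6.1).

**Theorem.** *The map*
$$T(\Omega)\times\mathbb Z^{(\widetilde\Sigma^+)}\to\mathbb H,\qquad(t,m)\mapsto\delta_t\prod\mathcal G(\sigma)^{m(\sigma)},\tag{3.1.1}$$
*is an isomorphism.*

Let $\eta$ be the geometric generic point $\operatorname{Spec}\Omega\to Y$. The functor $M\mapsto M_\eta$ from $D(H)$ to $D(T_\Omega)$ is t-exact. It commutes with convolution by (1.5.1), and it takes rank to Euler characteristic by (1.5.2). So it defines a homomorphism
$$\Phi:\mathbb L(H)\to\mathbb H.$$
Explicitly, $\Phi(M)$ is the unique constituent of $M_\eta$ with non-zero Euler characteristic. Viewing $\mathcal G(\sigma)$ as a sheaf on $H$ supported on $T$, we have $\Phi(\mathcal G(\sigma))=\mathcal G(\sigma)$.

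**3.2.** Let $\rho\in\Xi$ and $f\in T(K)$. For large $j$ the element $f^{p^j}$ is a rational map from $Y$ to $T$. Choose a dense open $Y^\circ\subset Y$ on which this map is defined and $\rho$ is a local system. The graph
$$Z_f:=\{(y,t)\in Y^\circ\times T:\ t^{p^j}=f^{p^j}(y)\}$$
projects to $Y^\circ$ by a finite universal homeomorphism. We denote its point over $y$ by $(y,f(y))$.

Define $P(\rho,f)$ by requiring $\mathcal FP(\rho,f)$ to be the intermediate extension of $\rho[d]$ from $Z_f$ to $Y\times T$. This is a simple perverse sheaf on $H$, independent of $j$ and $Y^\circ$. For $y$ in $Y^\circ$ we have
$$P(\rho,f)_y=\delta_{f(y)}\otimes\rho_y.\tag{3.2.1}$$
Hence $P(\rho,f)\in\mathbb L(H)$ and $\Phi(P(\rho,f))=\delta_f$.

By (1.5.1), the Fourier transforms of $P(\rho,f)*P(\rho',f')$ and $P(\rho\rho',ff')$ agree over a dense open subset of $Y$. So the latter sheaf is a constituent of the former complex. Thus $P:\Xi\times T(K)\to\mathbb L(H)$ is a homomorphism. It is injective because $\mathcal F$ is an equivalence.

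**3.3. Lemma.** *The image of $\Phi$ is identified by (3.1.1) with $T(K)\times\mathbb Z^{(\Sigma^+)}$.*

*Proof.* This subgroup lies in the image by 3.1 and 3.2. Conversely, let $\Phi(M)$ correspond to $(t,m)$. We can assume that $M$ has a model over $k$ and that $T$ is split over $k$. Every automorphism $\gamma$ of $\Omega$ over $k(Y)$ then fixes the isomorphism class of $M_\eta$, hence fixes $\Phi(M)$.

Take $\gamma$ trivial on $K$. It fixes all the $\mathcal G(\sigma)$, which come from $T_{\bar k}$, and it acts on skyscrapers through its action on $T(\Omega)$. So it fixes $t$. As $K$ is perfect, $t\in T(K)$.

Now take $\gamma$ extending the Frobenius automorphism of $\bar k$ over $k$. It preserves the subgroup of skyscrapers. Replacing $\gamma$ by its inverse if necessary, it sends $\mathcal G(\lambda,\kappa)$ to $\mathcal G(\lambda,\kappa^q)$. So the finite support of $m$ is permuted by $(\lambda,\kappa)\mapsto(\lambda,\kappa^q)$. Every $\kappa$ that occurs therefore satisfies $\kappa^{q^j}=\kappa$ for some $j>0$, and has finite order. $\square$

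**3.4. Lemma.** *The kernel of $\Phi$ consists of the sheaves $P(\rho,1)$.*

*Proof.* Let $M\in\mathbb L(H)$. The simple sheaf $\mathcal FM$ is the intermediate extension of $V[z]$, where $V$ is an irreducible local system on a smooth irreducible subvariety $Z\subset Y\times T$ of dimension $z$. Since $M_\eta\neq0$, the variety $Z$ dominates $Y$. Shrinking $Z$, we can assume that the reduced geometric generic fiber $Z_\eta$ is smooth. All its components have dimension $z-d$. Intermediate extension commutes with passage to the geometric generic fiber, so $M_\eta$ is the intermediate extension of $V|_{Z_\eta}[z-d]$.

The function field of a component of $Z_\eta$ is a compositum of $\bar k(Z)$ and $\Omega$ over $\bar k(Y)$. It is a normal extension of $\bar k(Z)$. By Clifford's theorem, $V|_{Z_\eta}$ is semisimple. Hence $M_\eta$ is a direct sum of simple perverse sheaves whose supports all have dimension $z-d$.

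Suppose now that $\Phi(M)=\delta_1$. Then $z=d$, so $M_\eta$ has finite support. Its Euler characteristic is $1$, hence $M_\eta=\delta_1$. It follows that $Z$ is open in $Y\times1$ and that $V$ is an invertible local system. Since $V$ comes from a finite field, it has finite order over $\bar k$ ([D2] 1.3.4). So $M=P(\rho,1)$ for some $\rho\in\Xi$. $\square$

**3.5.** *Proof of the theorem in 0.3.* By 3.2–3.4, the map $(\rho,f,m)\mapsto P(\rho,f)\prod\mathcal G(\sigma)^{m(\sigma)}$ is an isomorphism
$$\Xi\times T(K)\times\mathbb Z^{(\Sigma^+)}\xrightarrow{\ \sim\ }\mathbb L(H).\tag{3.5.1}$$
By 1.3, direct image identifies $\mathbb L(H)$ with the subgroup of elements of $\mathbb L(G)$ supported on $H$. By the proposition in 2.1, the homomorphism
$$G(\bar k)\times\mathbb L(H)\to\mathbb L(G),\qquad(g,M)\mapsto\delta_g*M,$$
is surjective. Its kernel consists of the pairs $(h^{-1},\delta_h)$ with $h\in H(\bar k)$. For $h=(u,t)$, the sheaf $\mathcal F\delta_h$ is $\rho_u[d]$ on $Y\times t$, so $\delta_h=P(\rho_u,t)$. This proves the assertions about (0.3.1).

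It follows that $\Xi$ embeds in $\mathbb L(G)$, with quotient
$$\bigl(S(\bar k)\times T(K)\bigr)/T(\bar k)\ \times\ \mathbb Z^{(\Sigma^+)}.$$
By (2.5.1), the first factor is $S(K)$. This gives (0.3.2). $\square$

## 4. Determinants and Gauss sums

We return to the original field $k$. The torus $T$ need not be split.

**4.1.** The set $\Sigma$ carries the free involution $\sigma=(\lambda,\kappa)\mapsto\bar\sigma=(\lambda^{-1},\kappa^{-1})$. The Verdier dual of $(L_\psi\otimes\kappa)[1]$ is geometrically the translate of $(L_\psi\otimes\kappa^{-1})[1]$ by $-1$. Therefore
$$\mathcal G(\sigma)\,\mathcal G(\bar\sigma)=\delta_{\lambda(-1)}.\tag{4.1.1}$$
For $M\in\mathbb L(G)$, extend its exponent $m$ in (0.3.1) to a function $m_M$ on $\Sigma$ by $m_M(\bar\sigma)=-m_M(\sigma)$. By (4.1.1), for every $\sigma\in\Sigma$ the function attached to $\mathcal G(\sigma)$ is $1$ at $\sigma$, $-1$ at $\bar\sigma$, and $0$ elsewhere.

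Let $\mathbb L^0$ be the kernel of $M\mapsto m_M$. It consists of the products $\delta_gP(\rho,f)$, and there is an exact sequence
$$1\to\Xi\to\mathbb L^0\to S(K)\to1.\tag{4.1.2}$$
The group $\Gamma:=\operatorname{Gal}(\bar k/k)=\operatorname{Gal}(K/K_0)$ acts on all these objects. The constructions of $\delta_g$, $P(\rho,f)$, and $\mathcal G(\sigma)$ commute with this action. Hence the map $M\mapsto m_M$ and the sequence (4.1.2) are $\Gamma$-equivariant.

**4.2. Proposition.** *Let $M$ be a model over $k$ of an element of $\mathbb L(G)$. Then, for suitable data, $\hat t_M(\chi)$ equals the right-hand side of (0.5.2) for almost all $\chi$.*

*Proof.* (a) The function $m_M$ is $\Gamma$-invariant. Form a finite $\Gamma$-set $I$ by taking $m_M(\sigma)$ copies of each $\sigma$ with $m_M(\sigma)>0$. Write $(\lambda_i,\kappa_i)$ for the pair underlying $i\in I$. Let $E$ be the étale $k$-algebra that corresponds to $I$, and put $R:=\operatorname{Res}_{E/k}\mathbb G_m$, so $R_{\bar k}=\mathbb G_m^I$.

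The homomorphism $\lambda:=\prod\lambda_i:R\to T$ is defined over $k$. The local system $\boxtimes\kappa_i$ is multiplicative and invariant under Frobenius. So it is trivialized by the Lang isogeny, and equals $L_\kappa$ for a character $\kappa$ of $R(k)=E^\times$. Consider the complex
$$C_E:=\lambda_!(L_{\psi\circ\operatorname{Tr}}\otimes L_\kappa)[\,|I|\,]$$
over $k$. Over $\bar k$ it is the convolution of the $\mathcal G(\lambda_i,\kappa_i)$. For every $\chi$, the complex $R\Gamma_c(G_{\bar k},C_E\otimes L_\chi)$ is a line in degree $0$ on which $\mathrm{Fr}_n$ acts by $\tau(\chi)$. Let $N$ be the constituent of $C_E$ given by the lemma in 1.2. By construction, $m_N=m_M$.

(b) The class of $MN^{-1}$ is thus a $\Gamma$-invariant element of $\mathbb L^0$. Its image in $S(K)$ lies in $S(K_0)$. We have $A(K_0)=A(k)$ by (2.5.1), and $G(k)\to A(k)$ is surjective by Lang's theorem. So this image comes from some $g\in G(k)$ and $f\in T(K_0)$.

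Dividing by $\delta_gP(1,f)$, we get a $\Gamma$-invariant element of $\Xi$. Since $H^2(\Gamma,\mathbb Q/\mathbb Z)=0$, it extends to a character $\rho$ of finite order of the absolute Galois group of $K_0$.

(c) The construction of 3.2, performed over $k$, now gives a model of $P(\rho,f)$. Put
$$C:=\delta_g*P(\rho,f)*C_E.$$
For almost all $\chi$ the point $y=y(\chi)$ lies in $Y^\circ$. For such $\chi$, by (3.2.1) and the Künneth formula, $R\Gamma_c(G_{\bar k},C\otimes L_\chi)$ is a line in degree $0$, and
$$\hat t_C(\chi)=\chi(g)\,\rho(\mathrm{Fr}_y)\,\chi(f(y))\,\tau(\chi).$$
By (a) and (b), the constituent of $C$ of rank $1$ is isomorphic to $M$ over $\bar k$. By 1.2, there is $\alpha$ with $\hat t_M(\chi)=\alpha^n\hat t_C(\chi)$ for almost all $\chi$. $\square$

**4.3.** *Proof of the theorem in 0.5.* Put $M_i:={}^p\mathcal H^i(h_!F)$. By the projection formula and 1.1, for almost all $\chi$ we have
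$$H^i_c(X_{\bar k},F\otimes h^*L_\chi)=H^0_c(G_{\bar k},M_i\otimes L_\chi).$$
Using the products and inverses of models from 1.2, set $M:=\prod_i(\det M_i)^{(-1)^i}$. By (1.2.1), $\Delta(\chi)=\hat t_M(\chi)$ for almost all $\chi$. Apply 4.2. $\square$

**4.4.** *Proof of the corollary in 0.5.* Let $M$ be as in 4.3, and let $N$ be a twist of $M$ that is pure of weight $0$. Then $\hat t_N(\chi)=\beta^{-n}\Delta(\chi)$ for a constant $\beta$ and almost all $\chi$. By 1.1 and purity, these numbers have absolute value $1$.

Suppose that the class of $M$ in $\mathbb L(G)$ has finite order $r$. By 1.2, $\hat t_N(\chi)^r=\gamma^n$ for a constant $\gamma$ and almost all $\chi$. After multiplying $\beta$ by an $r$-th root of $\gamma$, the numbers $\beta^{-n}\Delta(\chi)$ are $r$-th roots of unity.

Suppose that the order is infinite. For $j\ge1$ the model $N^j$ from 1.2 is not geometrically isomorphic to $\delta_1$. It is a twist of a sheaf of weight $0$, and the twisting constant has absolute value $1$ because $|\hat t_{N^j}|=|\hat t_N|^j=1$ for almost all $\chi$. By 1.4 with $c=1$, the mean of $\hat t_N(\chi)^j$ over the non-exceptional characters tends to $0$. Weyl's criterion gives equidistribution.

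Finally, $\Xi$ is a torsion group, and the torsion subgroup of $S(K)$ is $S(\bar k)$. By (0.3.2), the class of $M$ has finite order if and only if $m_M=0$ and its image in $S(K)$ is constant. In that case 4.2 gives $E=0$ and constant $f$. Conversely, if (0.5.2) holds with $E=0$ and constant $f$, then $\alpha^{-n}\Delta(\chi)$ is a root of unity of bounded order, which excludes equidistribution. $\square$

**Notation.** $A$, $H$, $S$, $T$, $U$ 0.3; almost all 0.1; $\det M$ 1.2; diffuse 2.1; $\operatorname{eu}$ 1.1; $\mathcal E$, $\mathcal F$, $M_y$ 1.5; $\mathcal G(\sigma)$ 0.3; $\mathbb H$, $\Phi$ 3.1; $K$, $K_0$ 0.3; $\mathbb L(G)$, $\operatorname{rk}$ 0.1; $\mathbb L^0$, $m_M$ 4.1; $P(\rho,f)$ 3.2; $Y$ 1.5; $\Delta$, $\tau$ 0.5; $\Xi$, $\Sigma$, $\Sigma^+$ 0.3.
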